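\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\CC{\mathbb C}
\def\FF{\mathbb F}

\begin{document}

\title{Foulkes' conjecture below the quadratic range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Foulkes' conjecture, that $S^a(S^bV)$ embeds into $S^b(S^aV)$,
for all $b\ge Ca^{9/7}$, where $C$ is an absolute constant. The argument combines
a quantitative semigroup property of plethysm coefficients with a vanishing
theorem for Koszul modules.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $V=\CC^N$ with $N$ large. The \emph{plethysm coefficients} $p_\la(d,s)$ are the
multiplicities of the irreducible $GL(V)$-modules $V_\la$ in
$$
S^d(S^sV)\,=\,\bigoplus_{\la\vdash ds}\,V_\la^{\oplus p_\la(d,s)}.
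$$
\emph{Foulkes' conjecture}~\cite{Fou}, made in 1950, states that
$$
(\circ)\qquad p_\la(a,b)\,\le\,p_\la(b,a)
$$
for all $a\le b$ and all $\la\vdash ab$. For $\la$ with two rows, the two sides are
equal by Hermite reciprocity. The conjecture holds for $a\le5$, see
\cite{Thr,DS,McK,CIM}, and Brion~\cite{Bri} proved it for $b$ sufficiently large
in terms of~$a$. The strongest results known to us are in two recent preprints of
OpenAI, which treat $a=6$ \cite{O1} and $b\ge a(a-1)$ \cite{O2}.

Pak and Panova~\cite{PP} obtained strict unimodality of $q$-binomial coefficients
by checking small cases, and extending them in both parameters with the
\emph{semigroup property}. We apply this idea to the two parameters of a plethysm.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that $(\circ)$ holds for all $a\ge1$,
all $b\ge Ca^{9/7}$ and all $\la\vdash ab$.
\end{thm}

This does not settle the whole conjecture: we leave open the range $a<b<Ca^{9/7}$.
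For partitions which are not close to having two rows, we reach an almost linear bound.

\begin{thm}\label{t:thick}
Fix $r\ge3$ and $\ve>0$. If $a$ is large enough and $b\ge a^{1+\ve}$, then $(\circ)$
holds for every $\la\vdash ab$ with
$$
\la_r+\la_{r+1}+\ldots\ \ge\ a^{r/(r-1)+\ve}.
$$
\end{thm}

Regard the elements of $(S^sV)^{\otimes d}$ as polynomials in a $d$-tuple of vectors.
Call $\mu\vdash ds$ \emph{$(d,s)$-separating} if there are a highest weight vector
$F\in(S^sV)^{\otimes d}$ of weight~$\mu$ and a $d$-tuple~$v$, such that $F(v)\ne0$
and $F(\pi v)=0$ for every permutation $\pi\ne1$. Here $(\pi v)_i=v_{\pi(i)}$.
Such partitions let us bound plethysm coefficients from below by Kostka numbers.

\begin{lemma}[Additivity Lemma]\label{l:add}
If $\mu$ is $(d,s)$-separating and $\nu\vdash dt$, then
$$
p_{\mu+\nu}(d,s+t)\,\ge\,K_{\nu,(t^d)}/d!\,.
$$
In particular, $p_\mu(d,s)>0$.
\end{lemma}

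After the preliminaries, we construct the separating partitions needed for
Theorem~\ref{t:thick}. We then treat the shapes which that theorem misses, by
studying products of linear forms. Section~\ref{s:proofs} assembles the proofs,
and Section~\ref{s:fin} discusses earlier work and what remains open.

\section{Plethysm coefficients}

\noindent
See \cite{Ful,Mac} for the standard facts in this section. We identify a partition
with the multiset of its columns, so that $\la+\mu$ is the union of multisets.

Let $v_1,\dots,v_d\in\CC^N$. For an ordered $\ell$-subset $I$ of $[d]=\{1,\dots,d\}$,
the \emph{bracket} $[I]$ is the determinant of the first $\ell$ coordinates of the
vectors $v_i$, $i\in I$. To \emph{fill} a column of length~$\ell$ is to choose such
a set~$I$. Let $H_\la(\al)$ be the space of highest weight vectors of weight~$\la$ in
$S^{\al_1}V\otimes\cdots\otimes S^{\al_d}V$. It has dimension $K_{\la\al}$, and is
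spanned by the products of brackets given by those fillings of the columns of~$\la$
which use each index~$i$ exactly $\al_i$ times. We have
$$
p_\la(d,s)=\dim H_\la(s^d)^{S_d}
\qquad\text{and}\qquad
H_\la(\al)\cdot H_\mu(\be)\subseteq H_{\la+\mu}(\al+\be).
$$
Multiplying highest weight vectors in the domain $\bigoplus_dS^d(S^sV)$ gives the
following well-known result.

\begin{thm}[Semigroup property]\label{t:semi}
If $p_\mu(e,s)>0$, then $p_{\la+\mu}(d+e,s)\ge p_\la(d,s)$.
\end{thm}

For $\ell(\nu)\le d$, let $\dim_d\nu$ be the dimension of the irreducible
$GL_d$-module of weight~$\nu$. Let $\kappa_d(\nu)=K_{\nu\al}$, where the $d$ entries
of~$\al$ differ by at most~$1$. This is the largest weight multiplicity of that
module. Counting weights and using products, we get
\begin{equation}\label{e:dim}
\begin{gathered}
\kappa_d(\nu)\ge\binom{|\nu|+d}{d}^{-1}\dim_d\nu,\qquad
\kappa_d(\mu+\nu)\ge\kappa_d(\nu),\\
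\dim_d(\mu+\nu)\le\dim_d\mu\cdot\dim_d\nu,\qquad
\dim_d\nu\le\min\bigl\{d^{|\nu|},\,(|\nu|+1)^{d\,\ell(\nu)}\bigr\}.
\end{gathered}
\end{equation}
Also, $p_\la(a,b)=0$ if $\ell(\la)>a$, and $p_\la(a,b)\le\dim_a\la$ otherwise.

The next construction is due to B\"urgisser and Ikenmeyer~\cite{BI}.

\begin{lemma}\label{l:rect}
Let $\rho$ consist of $2a$ columns of length~$k$, where $2k\le\binom{2a}{a}$.
Then $p_\rho(2k,a)>0$.
\end{lemma}

\begin{proof}
Choose $a$-element sets of columns $A_1,\dots,A_k$ which, with their complements,
form $2k$ distinct sets. In row~$i$, write $i$ in the columns of~$A_i$ and $k+i$
elsewhere. Symmetrize the product of brackets, and evaluate it at
$(e_1,\dots,e_k,e_1,\dots,e_k)$. In a nonzero term, two indices with the same vector
have no common column, so they are $i$ and $k+i$. Then all $2a$ brackets have the
same value $\pm1$, and the term equals~$1$.
\end{proof}

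We also use two elementary facts.
\begin{itemize}
\item[(F)] Let $(\be_i)$ and $(k_j)$ be nonnegative integers with the same sum
$\Sigma>0$, such that $\be_ik_j\le\Sigma$ for all $i,j$. Then some $0/1$ matrix has
these row and column sums. Indeed, $(\be_ik_j/\Sigma)$ is a fractional solution,
and the integrality theorem for flows applies.
\item[(Z)] From any multiset of integers one can delete fewer than $D$ elements to
make the sum divisible by~$D$. Indeed, among any $D$ integers some nonempty subset
has sum divisible by~$D$.
\end{itemize}

\section{Separating partitions}

\noindent
In this section $r\ge3$ and $\de>0$ are fixed, and $a$ is large in terms of them.
Implied constants may depend on $r$ and~$\de$. Put $g=\lceil\log^2a\rceil$.

\begin{lemma}\label{l:small}
Let $g\le n\le a^3$ and $r\le k\le2r$. There is an integer
$s_k\le n^{1/(r-1)}(\log a)^{O(1)}$ such that the following holds for generic
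$u_1,\dots,u_n\in\CC^k$. For every interval $J\subseteq[n]$ of size $h\ge g$, there is
a polynomial $\varphi_J$ in the $k\times k$ brackets of $h$ vectors, of degree $s_k$ in
each vector, which is nonzero at $(u_i)_{i\in J}$, and vanishes at all other orderings
of this tuple and at all orderings of the other intervals of size~$h$.
\end{lemma}

\begin{proof}
We first work over a finite field. Take a prime $q$ between $n^{1/(r-1)}g^{2r}$ and
twice this number, and let $\Pi=\mathbb P^{k-1}(\FF_q)$. Choose $u_1,\dots,u_n\in\Pi$
one by one. Each is uniform among the points which are new, and lie in no subspace
spanned by at most $k-1$ of the preceding $2g$ points. The excluded proportion is at
most $n/|\Pi|+(2g+1)^{k-1}/q=o(1)$. So at each step every point has probability
at most $2/|\Pi|$.

We claim that, with positive probability, no $\ga\ne1$ in $PGL_k(\FF_q)$ maps $g$
consecutive points into $\Omega=\{u_1,\dots,u_n\}$. Fix $\ga$ and the $g$ indices.
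If $\ga u_i=u_{j(i)}$ for all of them, then $j$ is injective, so we can select
$\lceil g/3\rceil$ indices for which the sets $\{i,j(i)\}$ are disjoint. A relation
with $j(i)\ne i$ determines the later point from the earlier one. A relation with
$j(i)=i$ puts $u_i$ in one of at most $k$ proper eigenspaces of~$\ga$. Thus the
probability is at most
$$
2^g\bigl(2n/|\Pi|+2k/q\bigr)^{g/3}\,\le\,2^{-g}.
$$
There are only $a^{O(1)}$ choices of $\ga$ and the indices. This proves the claim,
and we fix such points.

Cut $J$ into intervals of sizes between $g$ and~$2g$. Take one of them, with vector
variables $x_1,x_2,\ldots$\ \ Let $\Delta_j(x)$ be the bracket of $x_1,\dots,x_k$
with $x_j$ replaced by~$x$, and put
$$
\eta_j(x)\,=\,\Delta_j(x)\prod_{j'\ne j}\Delta_{j'}(x_{k+1}),\qquad 1\le j\le k.
$$
If $x_1,\dots,x_{k+1}$ is a projective frame, these are the homogeneous coordinates
of~$x$ in it. On~$\Pi$, the form
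$\eta_1\prod_{j>1}\bigl(\eta_1^{q-1}-(\eta_j-c_j\eta_1)^{q-1}\bigr)$
is nonzero only at $(1:c_2:\cdots:c_k)$. For each $i>k+1$, evaluate this form at
$\eta(x_i)$, taking for the $c_j$ the coordinates of the $i$-th point of our interval
in the frame of its first $k+1$ points. Multiply the results together, and by the
$k+1$ brackets of $x_1,\dots,x_{k+1}$.

The product is nonzero exactly at the projective images of the interval. It is
homogeneous in each vector, of degree at most $3gk^2q$. By~(F), we can multiply it by
more brackets to make all degrees equal to $s_k=6gk^3q$. These brackets are nonzero
at the interval, since any $k$ of its points are independent. Multiply over the
intervals. By the claim, the resulting polynomial vanishes at every tuple of points
of~$\Omega$ other than $(u_i)_{i\in J}$.

Lift these bracket polynomials to~$\mathbb Z$. Take them for all $J$ of size~$h$,
with their arguments permuted in all ways, and form the square matrix of their values
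at all orderings of all intervals of size~$h$. Its determinant is an integer
polynomial in $u_1,\dots,u_n$ which is nonzero modulo~$q$. So the matrix is invertible
for generic complex~$u_i$, and suitable linear combinations give the~$\varphi_J$.
\end{proof}

To use long columns efficiently, we let one long bracket do the work of many short ones.

\begin{lemma}\label{l:sep}
Let $\mu\vdash ds$, where $a^\de\ell(\mu)\le d\le a^2$ and $s\ge a^\de d^{1/(r-1)}$.
Suppose that, for some integer $m\ge1$, the columns with length in $[rm,2rm]$ make up
at least half of the columns of~$\mu$ and contain at least half of its boxes.
Then $\mu$ is $(d,s)$-separating.
\end{lemma}

\begin{proof}
Call these columns \emph{good}, and put $h=d/m\ge a^\de$. There are at least
$hs/(4r)$ good columns.

\smallskip\noindent
\emph{Step 1: the tuple.}
Give coordinate $j$ the \emph{color} $c\in[m]$ if $j\equiv c\pmod m$. For a column $C$
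of length~$\ell$, let $k_c(C)$ be the number of $j\le\ell$ of color~$c$. It equals
$\lfloor\ell/m\rfloor+1$ if $c$ is at most the remainder of $\ell$ modulo~$m$, and
$\lfloor\ell/m\rfloor$ otherwise. For good columns, $r\le k_c(C)\le2r$. The numbers
$n_c=\sum_Ck_c(C)$ have average~$hs$, differ by at most~$\mu_1$, and are at least
$3\mu_1/2$. So their ratios are at most~$5/3$.

Cut $[0,ds]$ into intervals of lengths $n_1,\dots,n_m$, and also into $d$ intervals
of length~$s$. Let $\sigma_{ic}$ be the length of the overlap of the $c$-th interval
of the first kind with the $i$-th of the second. Put $J_c=\{i:\sigma_{ic}>0\}$.
An index is \emph{shared} if it lies in two of these sets. It is then last in some
$J_c$ and first in~$J_{c+1}$. Assign each $i$ to one color with $\sigma_{ic}\ge s/2$.
This splits $[d]$ into intervals $B_c\subseteq J_c$ of size $n_c/s+O(1)$, called
\emph{blocks}. Their sizes lie in $[h/2,2h]$.

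Take $N$ to be a large multiple of~$m$. For $i\in J_c$, let $u_{ic}$ be a generic
vector supported on the coordinates of color~$c$, and let $v_i=\sum_cu_{ic}$.
We also regard the $u_{ic}$ as a single sequence of at most $2d$ vectors in
$\CC^{N/m}$, ordered by $c$ and then by~$i$. We apply Lemma~\ref{l:small} to their
first $k$ coordinates, and write $s_0=\max_ks_k$. Note that $s_0=o(s)$.

Let $K_1=\lceil h\log^2a\rceil$ and $K_2=\lceil2(r+1)hs_0\rceil$. Take
$2K_1+2K_2=o(hs)$ good columns, sorted by increasing remainder. Split them, in this
order, into sets $T_1,G_1,G_2,T_2$ of sizes $K_2,K_1,K_1,K_2$.

\smallskip\noindent
\emph{Step 2: keeping the blocks together.}
Fill each $C\in G_1\cup G_2$ by a set $I_C$ made of independent uniform
$k_c(C)$-subsets of the blocks~$B_c$. We show that the following hold with
probability $1-o(1)$.
\begin{itemize}
\item[(a)] Every index lies in at most $\log^3a$ of the sets~$I_C$.
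\item[(b)] Let $X,Y\subseteq[d]$ be disjoint, where $|Y|\le2$ and $|X|$ is the number
of unshared indices in~$J_c$. If $|I_C\cap X|=k_c(C)$ whenever $I_C\cap Y=\varnothing$,
then $X=B\setminus Y$ for some block~$B$.
\end{itemize}
Part (a) is the Chernoff bound. For~(b), put
$$
t_B=\min\bigl\{|X\cap B|,\ |B\setminus(X\cup Y)|\bigr\},\qquad t=\sum_Bt_B\le2h.
$$
If $t=0$, then $X$ is a union of sets $B\setminus Y$, and by its size there is exactly
one of them. In general, $X$ differs in $t$ elements from a union of at most three
such sets. So there are at most $(d+1)^{t+6}$ triples $(c,X,Y)$ with a given $t\ge1$.

Fix such a triple and a column~$C$. Condition on $I_C\cap Y=\varnothing$, which has
probability at least~$1/2$. The variables $|I_C\cap X\cap B|$ are independent. Each
takes two consecutive values with probability $\Omega(t_B/h)$ apiece, by using zero
or one element of the smaller of the sets $X\cap B$ and $B\setminus(X\cup Y)$. We may
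therefore generate it so that, with probability $\Omega(t_B/h)$, it is decided by a
fair coin. Some coin is tossed with probability $\Omega(t/h)$, and in that case
$|I_C\cap X|\ne k_c(C)$ with probability at least~$1/2$. So the triple passes all
columns with probability $\exp(-\Omega(t\log^2a))$, and a union bound gives~(b).

Fix sets satisfying (a) and~(b), and let $F_0=\prod_C[I_C]$. Then $F_0(v)\ne0$ by
genericity. Suppose $F_0(\pi v)\ne0$. Let $X_c$ and $Y_c$ be the preimages under $\pi$
of the unshared and the shared indices of~$J_c$. If $I_C$ avoids~$Y_c$, then color~$c$
splits off in the determinant $[I_C](\pi v)$, which forces $|I_C\cap X_c|=k_c(C)$.
By~(b), we have $X_c=B_{\tau c}\setminus Y_c$ for some color $\tau c$. The sets $X_c$
are disjoint, so $\tau$ is a permutation. The set $\pi(B_{\tau c})$ lies in $J_c$ and
contains all its unshared indices, so it is an interval.

Let $\theta$ be the largest remainder in~$G_1$. By~(a), each of $G_1$ and $G_2$
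contains a column $C$ with $I_C\cap Y_c=\varnothing$, and for this column
$k_{\tau c}(C)=k_c(C)$. Since the columns are sorted, it follows that
\begin{equation}\label{e:match}
k_{\tau c}=k_c\ \text{ on }T_1\text{ for all }c>\theta,\qquad
k_{\tau c}=k_c\ \text{ on }T_2\text{ for all }c\le\theta.
\end{equation}

\smallskip\noindent
\emph{Step 3: fixing every index.}
For each color $c$, choose $k$ such that $k_c(C)=k$ for at least $2hs_0$ columns
$C\in T_1$. Let $\varphi_c$ be the polynomial of Lemma~\ref{l:small} for this $k$ and
the interval $(u_{ic})_{i\in B_c}$. It is a combination of products of $|B_c|s_k/k$
brackets, which we index by a fixed set of that many of these columns. Give every
other $C\in T_1$ a fixed $k_c(C)$-subset of~$B_c$, going around $B_c$ cyclically, and
multiply $\varphi_c$ by the brackets of these subsets. Each term now has one bracket
$[I_{c,C}]$ for each $C\in T_1$.

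Expand the product over all colors, and replace $\prod_c[I_{c,C}]$ by the long bracket
$[I_{1,C}\cdots I_{m,C}]$. Call the result~$F_1$, and define $F_2$ from $T_2$ in the
same way. Both are homogeneous of degree $O(s_0)$ in each vector.

Let $F_0(\pi v)\ne0$, let $c>\theta$, and evaluate a long bracket of $F_1$ at~$\pi v$.
Expand it by choosing one color component of every shared vector. Call $c'$ the
\emph{default} color of the vectors in positions~$B_{\tau c'}$. A nonzero term has
exactly $k_{c'}(C)$ vectors of each color~$c'$. By~\eqref{e:match}, the default choice
gives the right number of vectors with colors at least~$c$. Only the vector shared
by $J_{c-1}$ and $J_c$ can change this number, so if it is present it keeps its
default color. The same holds for the vector shared by $J_c$ and~$J_{c+1}$.

Hence the long bracket equals the short bracket of the vectors $u_{\pi(i),c}$,
$i\in I_{\tau c,C}$, times a factor independent of~$I_{\tau c,C}$. Therefore
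$F_1(\pi v)$ has the factor
$$
\varphi_{\tau c}\bigl(u_{\pi(i),c}:i\in B_{\tau c}\bigr).
$$
For $c\le\theta$ the same is true of $F_2(\pi v)$, by counting colors from below.
By Lemma~\ref{l:small}, this factor vanishes unless $\tau c=c$ and $\pi$ fixes $B_c$
pointwise. So $F_0F_1F_2$ vanishes at $\pi v$ for all $\pi\ne1$. At $v$ itself the
long brackets factor over all colors, so $F_1(v)F_2(v)\ne0$.

\smallskip\noindent
\emph{Step 4: the remaining columns.}
Let $\al_i=o(s)$ be the degree of $F_0F_1F_2$ in~$v_i$. Put $\be_{ic}=\sigma_{ic}-\al_i$
for $i\in B_c$, and $\be_{ic}=\sigma_{ic}$ otherwise. These numbers are nonnegative,
and $\sum_i\be_{ic}=\sum_Ck_c(C)$, summed over the unused columns. We fill these
columns so that $i$ occupies $\be_{ic}$ places of color~$c$.

Reserve $2s$ unused good columns. If the first index of $J_c$ is shared, give it its
places of color~$c$ in distinct columns among the first $s$ of them. If the last index
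is shared, do likewise with the other~$s$. Then no shared index appears twice in a
column. There are at least $h/2$ unshared indices in~$J_c$, each with
$s/2\le\be_{ic}\le s$. Every column has at most $\ell(\mu)/m+1\le h/4$ places of
color~$c$. So (F) completes the filling.

Each new bracket is nonzero at~$v$, because its expansion contains a product of
distinct generic entries. Multiplying $F_0F_1F_2$ by these brackets gives the required
element of $H_\mu(s^d)$.
\end{proof}

\section{Products of linear forms}

\noindent
Call a form \emph{split} if it is a product of linear forms. Regard $S^a(S^bV)$ as the
space of polynomials $T$ of degree~$a$ in the coefficients of a form of degree~$b$.
The coefficient of the monomial with exponent vector $\al$ has weight~$\al$.
The substitution $T\mapsto T(y_1\cdots y_b)$ is an equivariant map
$S^a(S^bV)\to S^b(S^aV)$. Thus $(\circ)$ holds for $\la$ whenever no nonzero $T$ of
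weight~$\la$ vanishes on all split forms.

The representation theory of $\mathfrak{sl}_2$ gives the following fact.
\begin{itemize}
\item[(S)] Let $G(x,z)$ be homogeneous of degrees $m$ and $n$ in the vectors $x$
and~$z$. If $(z\cdot\partial_x)^kG=0$ and $m-n\ge k$, then $G=0$.
\end{itemize}
For $T$ of degree $q+1$, let $L(Z;P)$ be the derivative of $T$ at the form $P$ in the
direction~$Z$. It is linear in $Z$ and has degree $q$ in~$P$. In the arguments of~$L$,
lower case letters denote linear forms.

\begin{lemma}\label{l:spread}
Let $Y$ be a form of degree $q\le b$. If $L(x^qQ;YQ)=0$ for all $x$ and all split~$Q$,
then $L(Z;YQ)=0$ for all $Z$ and all split~$Q$.
\end{lemma}

\begin{proof}
Let $G_j=L(x^{q+j}Q;Yz_1\cdots z_jQ)$, with $Q$ split of degree $b-q-j$. Applying
$z_j\cdot\partial_x$ gives a multiple of $G_{j-1}$, with $z_jQ$ in place of~$Q$.
By (S) and induction, all $G_j$ vanish. Finally, the powers $x^b$ span all forms.
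\end{proof}

The next lemma is the theorem of~\cite{O2}. We include a proof for completeness.

\begin{lemma}\label{l:quad}
If $T$ has degree $q+1$ and vanishes on all split forms of degree $b\ge q(q+1)$,
then $T=0$. Hence $(\circ)$ holds for $b\ge a(a-1)$.
\end{lemma}

\begin{proof}
We use induction on $q$, the case $q=0$ being clear. Binary forms split, so
$T((t^q+\epsilon x^q)Q)=0$ for split~$Q$. Differentiate in~$\epsilon$ and apply
Lemma~\ref{l:spread} to get $L(Z;t^qQ)=0$. By induction, this holds for all forms~$Q$.
Polarizing, we have $L(Z;t^qz_1^{b-q},\dots,t^qz_q^{b-q})=0$. Since $b-q(q-1)\ge q$,
fact~(S) lets us replace the arguments $t^qz_i^{b-q}$ by $z_i^b$ one at a time.
So $L=0$.
\end{proof}

To go further, we use the vanishing theorem for Koszul modules of Aprodu, Farkas,
Papadima, Raicu and Weyman. Let $W$ be a complex vector space of dimension $n\ge3$.
Let $\Theta_j$ be the space of polynomials $\omega(F,G)$ on $W\times W$ which have degree
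$j+1$ in~$F$, are linear in~$G$, and satisfy $\omega(F,F)=0$. Then $\Theta_0$ is the space
of alternating forms, and $\dim\Theta_j=(j+1)\binom{n+j}{j+2}$.

\begin{thm}[\cite{AFPRW}]\label{t:koszul}
Let $K\subseteq\Theta_0$ be a subspace whose elements have no common zero $(F,G)$ with
$F,G$ linearly independent. Then, for $j\ge n-3$, the space $\Theta_j$ is spanned by the
products of elements of~$K$ with polynomials of degree~$j$ in~$F$.
\end{thm}

\begin{lemma}\label{l:binary}
Let $q\ge1$. Let $\Lambda(Z;B)$ be linear in a binary form $Z$ of degree $q-1$, and
homogeneous of degree $q$ in a binary form $B$ of degree $q+1$. If $\Lambda(Z;t^2Z)=0$
for all $Z$ and all linear~$t$, then $\Lambda=0$.
\end{lemma}

\begin{proof}
Dehomogenize the forms. Let $M$ be the space of polynomials in $w,u_1,\dots,u_q$ which
are symmetric in the~$u_i$, of degree at most $q-1$ in~$w$ and at most $q+1$ in
each~$u_i$. Then $\Lambda(Z;B)$ is the value of a linear functional on $M$ at
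$Z(w)\prod_iB(u_i)$.

Let $W$ be the space of polynomials in $\xi$ of degree at most $q+1$. Substitute
$G=\prod_i(\xi-u_i)$ and $F=(\xi-w)G$ into $\omega\in\Theta_{q-1}$. The coefficient
of $w^q$ is $\pm\omega(G,G)=0$, so we get a map $\Theta_{q-1}\to M$. It is injective,
because a monic $F$ with distinct roots, together with its quotients by its linear
factors, spans~$W$. Both spaces have dimension $q\binom{2q+1}{q}$, so the map is onto.

Let $K$ be spanned by the Wronskians $F'(\tau)G(\tau)-F(\tau)G'(\tau)$, $\tau\in\CC$.
They satisfy the hypothesis of Theorem~\ref{t:koszul}, and are mapped to $G(\tau)^2$.
So $M$ is spanned by the polynomials $G(\tau)^2F(\tau_1)\cdots F(\tau_{q-1})$.
These correspond to pairs $(Z;t^2Z)$, and the functional vanishes on them.
\end{proof}

\begin{lemma}\label{l:thin}
Let $b\ge8a$ and $\la\vdash ab$. Then $(\circ)$ holds provided that
$$
\la_5+\la_6+\ldots\,\le\,\frac b8\qquad\text{and}\qquad
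\Bigl(1+\frac{8\la_3}b\Bigr)\Bigl(1+\frac{8\la_4}b\Bigr)\,\le\,\frac b{6a}\,.
$$
\end{lemma}

\begin{proof}
Suppose not. Then there is a nonzero homogeneous $T$ of degree $q+1\le a$ which
vanishes on split forms, and whose monomials have weight at most $\la$ in every
coordinate. Choose it of least degree. We prove by induction on $s\le q$ that
$$
(A_s)\qquad L(x^sQ;\,y_1\cdots y_sQ)=0\quad\text{for all }x,y_i\text{ and all split }Q.
$$
By Lemma~\ref{l:spread}, $(A_q)$ implies that all partial derivatives of $T$ vanish on
split forms. This contradicts the choice of~$T$.

Euler's identity gives $(A_0)$, and differentiating $T(yQ)=0$ gives~$(A_1)$.
Assume $(A_s)$ with $1\le s<q$. Fix $x$ and $Y=y_1\cdots y_{s-1}$, and put
$$
f(y,y';z_1,\dots,z_n)\,=\,L(x^{s+1}Q;\,Yyy'Q),\qquad Q=z_1\cdots z_n,\quad n=b-s-1.
$$
We must show that $f=0$.

By $(A_s)$, the functional $L(\,\cdot\,;Yt(t+\epsilon x)Q)$ vanishes at $x^stQ$ and at
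$x^s(t+\epsilon x)Q$. Subtract, divide by~$\epsilon$ and let $\epsilon\to0$. We get
$f=0$ whenever $y=y'$. Now fix a two-dimensional space $U$ of linear forms and a split
form $Q_0$ of degree $n-q+1$. Lemma~\ref{l:binary} applies to
$\Lambda(Z;B)=L(x^{s+1}ZQ_0;YBQ_0)$, where $Z\in S^{q-1}U$ and $B\in S^{q+1}U$. Thus
\begin{equation}\label{e:plane}
f=0\ \text{ if }y,\,y'\text{ and some }q-1\text{ of the }z_i
\text{ lie in a two-dimensional space.}
\end{equation}

Next we remove the condition on $y$ and~$y'$. Suppose $z_1,\dots,z_{3q}\in U$. Let
$y_0,y_0'$ be a basis of~$U$, and let $\ga$ be any linear map from $U$ to the space of
linear forms. Evaluate $f$ at
$$
y_0+\epsilon\ga(y_0),\qquad y_0'+\epsilon\ga(y_0'),\qquad
z_i+(\epsilon-\epsilon_i)\ga(z_i)\quad(i\le3q),
$$
keeping the other $z_i$ fixed. By~\eqref{e:plane}, the result vanishes when any $q-1$
of the $\epsilon_i$ are zero. So each of its monomials involves at least $2q+2$ of
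the~$\epsilon_i$. Setting all $\epsilon_i=\epsilon$, we obtain a multiple
of~$\epsilon^{2q+2}$. But now only $y$ and $y'$ depend on~$\epsilon$, so the degree
in $\epsilon$ is at most~$2q$, and the result is zero. As $\ga$ was arbitrary,
\begin{equation}\label{e:plane2}
f=0\ \text{ if some }3q\text{ of the }z_i\text{ lie in a two-dimensional space.}
\end{equation}

Suppose $f\ne0$, and let $z_{ij}$ be the coordinates of~$z_i$. By homogeneity we may
set all $z_{i1}=1$. Fix $y$, $y'$ and the $z_{i2}$ generically. This leaves a nonzero
polynomial in the $z_{ij}$ with $j\ge3$. Let $\prod z_{ij}^{\al_{ij}}$ be one of its
monomials of largest degree. By the Combinatorial Nullstellensatz~\cite{Alon}, the
polynomial is nonzero at some point with all $z_{ij}\in\{0,1,\dots,\al_{ij}\}$.

The bound on the weights of $T$ gives $\sum_i\al_{ij}\le\la_j$. Hence at least
$b-a-3b/8\ge b/2$ indices~$i$ satisfy
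$$
\al_{i3}\le8\la_3/b,\qquad\al_{i4}\le8\la_4/b,\qquad\al_{ij}=0\ \text{ for all }j\ge5.
$$
At least $3a$ of them have the same pair $(z_{i3},z_{i4})$. These $z_i$ differ only in
the second coordinate, so they lie in a two-dimensional space. This
contradicts~\eqref{e:plane2}.
\end{proof}

\section{The proofs}\label{s:proofs}

\begin{proof}[Proof of Lemma~\ref{l:add}]
Let $F$ be as in the definition of a separating partition, and put
$F_\sigma(v)=F(\sigma v)$ for $\sigma\in S_d$. At one tuple, the matrix
$\bigl(F_\sigma(\pi v)\bigr)_{\sigma,\pi}$ is a nonzero multiple of a permutation
matrix. It is therefore invertible for generic~$v$. Hence the map
$$
G\ \mapsto\ \Bigl(\,\sum_{\pi\in S_d}F_\sigma(\pi v)\,G(\pi v)\Bigr)_{\sigma\in S_d}
$$
embeds $H_\nu(t^d)$ into the sum of $d!$ copies of $H_{\mu+\nu}((s+t)^d)^{S_d}$.
For the last assertion, take $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:thick}]
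We may assume that $\ve\le1/10$, that $\ell(\la)\le a$, and, by Lemma~\ref{l:quad},
that $b\le a^2$. Put $\de=\ve/20$ and $j=\lceil1/\de\rceil+r$. A column is \emph{short}
if its length is less than~$r$. The other columns fall into at most $2\log a$
\emph{classes}, with lengths in $[rm,2rm)$ for $m=1,2,4,\ldots$\ \ A \emph{piece} is a
partition $\rho\vdash ea$ with $p_\rho(e,a)>0$.

We will write $\la$ as a sum of pieces, a $(d,s)$-separating partition~$\mu$, and a
partition $\nu\vdash d(a-s)$ with $\kappa_d(\nu)\ge d!\,\dim_a\la$. Then
Theorem~\ref{t:semi} and the Additivity Lemma give
$$
p_\la(b,a)\,\ge\,p_{\mu+\nu}(d,a)\,\ge\,\dim_a\la\,\ge\,p_\la(a,b).
$$

\smallskip\noindent
\emph{Step 1: removing pieces.}
Take any set of columns of~$\la$. If it has more than $2a^{1+2\de}$ columns of one
class, use (Z) to select between $a^{1+2\de}$ and $2a^{1+2\de}$ of them with total size
divisible by~$a$. They form a piece, by Lemma~\ref{l:sep} with $s=a$ and
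Lemma~\ref{l:add}. Any $2a$ short columns of equal length form a piece, by
Lemma~\ref{l:rect}. So we can \emph{reduce} the set, by removing pieces, to at most
$a^{1+3\de}$ columns with at most $a^{2+3\de}$ boxes.

\smallskip\noindent
\emph{Step 2: columns with a large Kostka number.}
Some class $\mathcal C$ has at least $w_0=a^{r/(r-1)+\ve}/(2\log a)$ boxes. Set aside
a set $M$ of its rightmost columns, with $a^{-4\de}w_0\le|M|\le2a^{-4\de}w_0$.
Here and below, $|\cdot|$ counts boxes.

Let $E_0$ consist of the first $\lfloor a^{1+5\de}/10\rfloor$ columns of~$\la$; note
that $\la_1\ge b$. Let $n=|E_0|$, and let $\ell_0\le11n/a^{1+5\de}$ be the length of
the last column of~$E_0$. By~\eqref{e:dim},
\begin{equation}\label{e:rest}
\log\dim_a(\la-E_0)\,\le\,a\ell_0\log(ab+1)\,=\,o(n).
\end{equation}
We claim that there are $d_0\in\{a^{1+5\de},a^{1+8\de}\}$ and a set of columns $E$
disjoint from~$M$, with $|E|\le ad_0/10$, such that
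$$
(\divideontimes)\qquad\kappa_d(E')\,\ge\,d!\,\dim_a\la
$$
whenever $d_0\le d\le2d_0$ and $E'$ is obtained from $E$ by deleting at most $j\ell_0$
columns.

First suppose $n\ge a^{1+6\de}$. Take $d_0=a^{1+5\de}$ and $E=E_0\setminus M$.
If $M$ meets~$E_0$, then $E_0$ contains the rest of~$\mathcal C$, so $n\ge w_0/2$.
In any case,
$$
|E_0-E'|\,\le\,4a^{-4\de}n+j\ell_0a\,=\,o(n/\log a).
$$
By \eqref{e:dim} and~\eqref{e:rest}, we get $\dim_a\la\le e^{o(n)}\dim_aE'$.
Every box of $E'$ has content $c$ with $-a<c\le d_0/10$, so $(d+c)/(a+c)\ge e$.
The hook-content formula now gives $\dim_dE'\ge e^{n-o(n)}\dim_aE'$. Finally,
$d!\binom{|E'|+d}{d}=e^{O(d\log a)}=e^{o(n)}$, and $(\divideontimes)$ follows
from~\eqref{e:dim}.

Now suppose $n<a^{1+6\de}$. Then $\ell_0\le11a^\de$ and
$\log\dim_a\la\le a^{1+7\de}$. Take $d_0=a^{1+8\de}$. The class $\mathcal C$ has at
least $w_0/2$ boxes outside $E_0\cup M$. Among these columns, some length
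$\ell\in[r,\ell_0]$ occurs at least $w_0/(2\ell_0^2)\ge a^{r/(r-1)+17\de}$ times.
Let $E$ consist of $\lceil a^{2\de}d_0^{r/(r-1)}\rceil$ of them.

Then $E'$ is a rectangle with $\xi d$ columns, where $a^{2\de}d^{1/(r-1)}/6\le\xi\le a$.
Weyl's formula gives $\dim_dE'\ge\xi^{\ell(d-\ell)}\ge\xi^{r(d-\ell)}$.
By~\eqref{e:dim},
$$
\frac{\kappa_d(E')}{d!}\ \ge\ \frac{\xi^{r(d-\ell)}}{(6\ell\xi)^d\,d^d}
\ =\ \xi^{-r\ell}\Bigl(\frac{\xi^{r-1}}{6\ell d}\Bigr)^d\ \ge\ e^d\ \ge\ \dim_a\la.
$$
This proves the claim.

Put $s_1=a^{2\de}d_0^{1/(r-1)}=o(a)$. It remains to find $\mu$ and~$\nu$ so that $\nu$
contains some such~$E'$, and the rest of $\la$ is a sum of pieces. There are two cases.

\smallskip\noindent
\emph{Step 3: short columns contain at least half of the boxes.}
For some $D<r$, the columns of length $D$ outside $E$ have at least $ab/(3r)$ boxes.
Call these columns \emph{bricks}. Choose $s\in[s_1,s_1+r]$ with $s\equiv a\pmod D$.
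Choose $\mu_0\subseteq M$ with $d_0s\le|\mu_0|\le d_0s+a$. This is possible because
$d_0s=O(a^{r/(r-1)+14\de})$. Reduce the columns other than $E$, $\mu_0$ and the bricks
to a set~$A$. Then $E$, $\mu_0$, $A$ and the bricks have $ab'$ boxes in all, for some
integer~$b'$.

By~(Z), we can move fewer than $D$ columns from $E+A$ to~$\mu_0$, so that the
remainder $\nu_0$ of $E+A$ has size divisible by~$D$. The enlarged $\mu_0$ has size
congruent to $ab'$, and hence to $sb'$, modulo~$D$. Adding fewer than $2s$ bricks, we
obtain $\mu$ with $|\mu|\equiv sb'\pmod{2Ds}$. Thus $d=|\mu|/s$ is an integer in
$[d_0,2d_0]$, and $d\equiv b'\pmod{2D}$. The columns taken from $M$ number at least
$a^{5\de}s$ and contain most of the boxes of~$\mu$. So $\mu$ is $(d,s)$-separating
by Lemma~\ref{l:sep}.

The number $d(a-s)$ is divisible by~$D$ and exceeds $|\nu_0|$. Since $ad=o(ab)$, there
are enough bricks to complete $\nu_0$ to a partition $\nu\vdash d(a-s)$. The unused
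bricks have $a(b'-d)$ boxes, a multiple of~$2aD$. They form pieces by
Lemma~\ref{l:rect}.

\smallskip\noindent
\emph{Step 4: short columns contain less than half of the boxes.}
Now some class, with lengths in $[\ell,2\ell)$, has at least $ab/(5\log a)$ boxes
outside $E_0\cup E$. From these columns reserve a set $R$ with
$a^{2+3\de}\le|R|\le2a^{2+3\de}$. There remain $k\ge ab/(12\ell\log a)$ of them.
At least $\binom kj/(ja)$ of their $j$-element subsets have the same number of boxes.

The sunflower lemma~\cite{ER} says that among more than $j!\,(t-1)^j$ sets of size~$j$,
some $t$ have all their pairwise intersections equal. Removing this intersection, we
get $\Omega(ka^{-\de})$ disjoint sets of columns, all with the same number $D$ of
boxes, where $\ell\le D\le j\ell_0$. Call these sets \emph{bricks}. Together they have
at least $a^{1-2\de}b\ge2ad_0$ boxes.

Let $d\in[d_0,2d_0]$ be a multiple of~$D$, and let $s=\lceil s_1\rceil$. Let $\mu$ be
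the sum of $ds/D$ bricks. It is $(d,s)$-separating by Lemma~\ref{l:sep}. By~(Z), we can
delete fewer than $D$ columns from~$E$, and then add bricks, to obtain
$\nu\vdash d(a-s)$. Reduce the columns outside $\mu$, $\nu$ and~$R$ to a set~$A$.

The size of $R+A$ is divisible by~$a$, and lies between $a^{2+3\de}$ and $3a^{2+3\de}$.
The set $R$ has at least as many columns and as many boxes as~$A$. So $R+A$ is a
piece, by Lemma~\ref{l:sep} with $s=a$ and Lemma~\ref{l:add}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $a$ be large, let $b\ge a^{9/7}$, and suppose that $(\circ)$ fails for~$\la$.
Theorem~\ref{t:thick} with $\ve=1/200$ and $r=3,4,5$ gives
$$
\la_3<a^{3/2+\ve},\qquad\la_4<a^{4/3+\ve},\qquad\la_5+\la_6+\ldots<a^{5/4+\ve}\le b/8.
$$
Therefore
$$
\Bigl(1+\frac{8\la_3}b\Bigr)\Bigl(1+\frac{8\la_4}b\Bigr)
\,\le\,81\,a^{11/42+2\ve}\,\le\,\frac{a^{2/7}}6\,\le\,\frac b{6a}\,,
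$$
contrary to Lemma~\ref{l:thin}. The finitely many remaining values of $a$ are covered
by Lemma~\ref{l:quad}, once $C$ is large enough.
\end{proof}

\section{Final remarks}\label{s:fin}

\subsection{}
Lemma~\ref{l:add} is named after its counterpart in~\cite{PP}. Cutting a partition into
groups of columns, each of which occurs, is also the method of Ikenmeyer and
Panova~\cite{IP} and of B\"urgisser, Ikenmeyer and Panova~\cite{BIP}. Products in the
inner degree appear in Brion's stability theorem~\cite{Bri} and in the proof of
Weintraub's conjecture~\cite{BCI}. Those arguments give positivity or monotonicity.
Separating partitions add a lower bound large enough to beat the other side
of~$(\circ)$.

\subsection{}
The use of $\mathfrak{sl}_2$ operators for Foulkes' conjecture goes back to
McKay~\cite{McK}. We claim no novelty for Lemmas \ref{l:spread} and~\ref{l:quad},
whose proofs follow the idea of~\cite{O2}. The preprints \cite{O1,O2} are quoted from
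memory, and no proof here relies on them. Lemma~\ref{l:binary} is a form of the
vanishing of the Weyman modules, which is used in~\cite{AFPRW} to prove Green's
conjecture for general curves.

\subsection{}
We do not prove that the map $T\mapsto T(y_1\cdots y_b)$ is injective for
$b\ge Ca^{9/7}$. For the shapes in Theorem~\ref{t:thick}, we compare multiplicities
without using it. The map is known not to be injective for $a=b=5$, see~\cite{MN}.

\subsection{}
The same proof allows any exponent greater than $23/18$ in place of~$9/7$.
For $b\ge a^{1+\ve}$ and large~$a$, Theorem~\ref{t:thick} shows that a counterexample
has fewer than $a^{3/2+\ve}$ of its $ab$ boxes below the second row. Since $(\circ)$ is
an equality for two rows, crude lower bounds cannot cover all such shapes. An almost
linear bound in Theorem~\ref{t:main} would follow from an extension of
Lemma~\ref{l:thin} to them.

\end{document}
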